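# Diffusive relaxation of integer-valued random surfaces at high temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Glauber dynamics of the two-dimensional Discrete Gaussian model at high temperature has relaxation time of order $L^2$ and mixing time $O(L^2\log L)$ on a box of side $L$. More generally, on every finite domain and for every boundary condition, the spectral gap is comparable to the principal Dirichlet eigenvalue. The high-temperature solid-on-solid model on the torus also has relaxation time of order $L^2$. The main step is to show that adding white noise makes these surfaces log-concave up to a very small error, at every scale and for every value of the field.

## 1. Introduction

Let $\Lambda\subset\mathbb Z^2$ be finite. For a symmetric matrix $M$ write $M(f)=(f,Mf)$. Let $A$ be the Dirichlet Laplacian,
$$A(f)=\sum_{\text{edges }xy}(f_x-f_y)^2,\qquad f=0\text{ off }\Lambda,$$
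and let $\lambda_1$ be its smallest eigenvalue. The *Discrete Gaussian model* is
$$\mu^b(h)\propto\exp\big(-\tfrac\beta2A(h)+(b,h)\big),\qquad h\in\mathbb Z^\Lambda .$$
The vector $b\in\mathbb R^\Lambda$ encodes arbitrary boundary conditions and external fields. The *solid-on-solid* (SOS) model has energy $\beta\sum_e|\nabla_eh|$. For small $\beta$ both surfaces are rough, with logarithmically divergent variance [FS81].

In the heat-bath Glauber dynamics, each height is resampled at rate one from its conditional law. The relaxation time $T_{\rm rel}$ is the best constant in
$$\operatorname{Var}F\le T_{\rm rel}\,\mathcal E(F),\qquad \mathcal E(F)=\sum_x\mathbb E\operatorname{Var}_xF .$$
A subscript $x$ denotes conditioning on all heights except $h_x$. In the rough phase the dynamics is expected to behave like the stochastic heat equation, so that $T_{\rm rel}\asymp L^2$. This prediction goes back to Chui and Weeks [CW].

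### Previous results

- Bauerschmidt and Bodineau [BB20] proved $T_{\rm rel}\asymp L^2$ for the *hierarchical* Discrete Gaussian model at high temperature. They identify convexity at large fields as the main obstacle to going beyond hierarchical models.
- Ganguly and Gheissari [GG] proved cutoff at time of order $L^2\log L$ for the real-valued free field. They raise the problem of obtaining such bounds for integer-valued surfaces, and note the lack of even subexponential bounds for models such as SOS.
- At low temperature, SOS mixes in time $\exp(L^{1/2+o(1)})$ [CLMST]. Nearly diffusive bounds are known for one-dimensional interfaces and for lozenge tilings, which have special exact structure [CMT, AT].
- Log-Sobolev inequalities for the massive continuum sine-Gordon model [BB21, R] concern the other side of the Kosterlitz–Thouless transition.
- At equilibrium, Gaussian scaling limits are known [BPR, O], as are logarithmic lower bounds on fluctuations for arbitrary boundary data [GS, OS].

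I know of no earlier polynomial bound on $T_{\rm rel}$ for either model on $\mathbb Z^2$ in the rough phase.

### New results

**Theorem 1.** There are absolute constants $\beta_0,c,C>0$ such that the following hold for every $0<\beta\le\beta_0$, every finite $\Lambda\subset\mathbb Z^2$ and every $b\in\mathbb R^\Lambda$.

(a) As quadratic forms, $(2\beta A)^{-1}\le\operatorname{Cov}_{\mu^b}(h)\le2(\beta A)^{-1}$.

(b) We have $c/\lambda_1\le T_{\rm rel}\le C/\lambda_1$. Moreover, for bounded $F\ge0$,
$$\operatorname{Ent}F\le\frac C{\lambda_1}\sum_x\mathbb E\operatorname{Ent}_xF .$$

(c) Put $m=(\beta A)^{-1}b$. The law $P_T(h,\cdot)$ of the dynamics started from $h$ satisfies
$$\|P_T(h,\cdot)-\mu^b\|_{\rm TV}^2\le\big(4\beta|h-m|^2+|\Lambda|\log(C/\beta)\big)e^{-c\lambda_1T}.$$

On a box of side $L$ we have $\lambda_1\asymp L^{-2}$. So $T_{\rm rel}\asymp L^2$, and the mixing time is $O(L^2\log L)$ when the boundary and initial heights are polynomially bounded in $L$. The upper bound in (a) is classical for $b=0$; the point here is that it holds for all $b$.

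On the torus $(\mathbb Z/L\mathbb Z)^2$, heights are taken modulo a global integer shift, and all sites are updated. We consider edge potentials $V_e:\mathbb Z\to\mathbb R$ with
$$0\le V_e(n+1)-2V_e(n)+V_e(n-1)\le2\beta.\tag{1}$$
This class includes both models above, at any tilt.

**Theorem 2.** Let $0<\beta\le\beta_0$, and let $L$ exceed an absolute constant. The SOS model on the torus satisfies
$$c_\beta L^2\le T_{\rm rel}\le C_\beta L^2 .$$
More generally, every normalisable model on the torus that obeys (1) satisfies $T_{\rm rel}\le C(L^2+\|\Sigma\|_{\rm HS})$. Here $\Sigma$ is the covariance matrix of $h$ minus its spatial average.

The results require small $\beta$ and do not reach the roughening temperature. SOS with fixed boundary heights is not treated.

### Method

We use the central idea of Dario and Wu's work on the Villain model in $d\ge3$ [DW], which builds on [FS82]. Integrating out a white-noise part of a Gaussian covariance turns an integer-valued model into a real-valued field with a convex, infinite-range Hamiltonian. That field can then be studied through the Helffer–Sjöstrand equation.

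In [DW] one smoothing step suffices, because the charges are locally neutral. In two dimensions each step leaves some non-convexity. We therefore smooth repeatedly, and use the convexity at one scale to prove a much better estimate at the next. Large fields cause no difficulty because, by the FKG inequality, the Hessian has nonpositive off-diagonal entries. Convexity is then a statement about its row sums, which we control by an annulus argument in the spirit of [MS, ISV].

The passage from covariance bounds to dynamics follows [BB19, BB21, BD, CE].

**Conventions.** Constants $C,c$ are absolute, and $p=200$. We write $|\cdot|$ for Euclidean norms and distances, and $\mathbf 1$ for the constant vector. A quantity is *negligible* if it is $O(t^k)$ as $t\to0$ for every $k$, uniformly in the model and the field.

## 2. Smoothing

A *model* is a Hamiltonian $H(h)=\sum_eV_e(\nabla_eh)$ on $\mathbb Z^\Lambda$ satisfying (1). The sum is over some set of nearest-neighbour edges, and $h=0$ off $\Lambda$. The model is *free* if $\Lambda$ is a rectangle or a torus and the sum is over the edges of $\Lambda$.

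For $0<t\le1$ and $\phi\in\mathbb R^\Lambda$, define
$$\mu_{t,\phi}(h)=e^{U_t(\phi)}\,e^{-H(h)-\frac t2|h-\phi|^2},$$
where $U_t$ is chosen to normalise the measure. Adding white noise of variance $1/t$ to $h$ gives a field $\phi$ with density proportional to $e^{-U_t}$, and $\mu_{t,\phi}$ is the conditional law of $h$ given $\phi$. The Hessian of $U_t$ is
$$Q_t=\nabla^2U_t=t-t^2\operatorname{Cov}_{t,\phi}(h).\tag{2}$$
Put
$$J_{xy}=-(Q_t)_{xy}\ \ (x\ne y),\qquad r=Q_t\mathbf 1,\qquad \sigma_x=\tfrac12\sum_{y\neq x}J_{xy}|x-y|^2 .$$
Every real symmetric matrix satisfies
$$M(f)=-\tfrac12\sum_{x,y}M_{xy}|f_x-f_y|^2+\sum_x(M\mathbf 1)_x|f_x|^2 .\tag{3}$$

Since the $V_e$ are convex, the FKG and Holley inequalities apply. Thus $J\ge0$, and $\mu_{t,\phi}$ is stochastically increasing in $\phi$ and in any prescribed heights.

**Lemma 3.** The following hold in every model.

(a) $\mu_{t,\phi}(|h_x-\mathbb Eh_x|\ge1+u)\le2e^{-tu^2/2}$. In particular $\operatorname{Var}h_x\le C/t$. The same bounds hold for one-site conditional laws.

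(b) The function $g_x=\mathbb E_xh_x$ is nondecreasing and $\theta$-Lipschitz in each neighbouring height, where $\theta=C\beta/t$.

(c) If $4\theta\le1$, then $\operatorname{Cov}_{t,\phi}(h_x,h_y)\le(C/t)(4\theta)^{|x-y|}$.

*Proof.* (a) Shifting all heights and using monotonicity gives $\mathbb E_{t,\phi+\mathbf 1}h_x\le\mathbb E_{t,\phi}h_x+1$. Tilting by $e^{\lambda h_x}$, with $\lambda>0$, raises $\phi_x$ by $\lambda/t$. It therefore raises $\mathbb Eh_x$ by at most $1+\lambda/t$. Integrating,
$$\log\mathbb Ee^{\lambda(h_x-\mathbb Eh_x)}\le\lambda+\lambda^2/2t .$$
Apply Markov's inequality. The lower tail and the conditional laws are handled identically.

(b) Raising a neighbour by one multiplies the conditional weight by $e^{v(n)}$, where $v$ has increments in $[0,2\beta]$. The new law lies stochastically between the old law and its tilt by $e^{2\beta n}$. By the variance bound in (a), this tilt moves the mean by at most $C\beta/t$.

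(c) The function $\theta\sum_{z\sim x}h_z-g_x$ is nondecreasing. For $y\ne x$, FKG gives
$$\operatorname{Cov}(h_x,h_y)=\operatorname{Cov}(g_x,h_y)\le\theta\sum_{z\sim x}\operatorname{Cov}(h_z,h_y).$$
Iterate this and use (a). ∎

We also use Poisson summation. For $T>0$, the measure proportional to $e^{-T(h-a)/2}$ on $\mathbb Z^n$ has covariance $T^{-1}+T^{-1}(\nabla^2\log\Theta)(a)T^{-1}$, where
$$\Theta(a)=\sum_{q\in\mathbb Z^n}e^{-2\pi^2(q,T^{-1}q)}\cos2\pi(q,a).$$
This has two consequences.

- **(P1)** If $t\le T\le2t$ and $n\le t^{-40}$, the covariance is $T^{-1}$ up to a negligible error.
- **(P2)** If $a=0$, the covariance is at most $T^{-1}$, since $\Theta$ is maximal at $0$.

### One step

For small $t$, set $t'=t^{3/2}$ and $1/s=1/t'-1/t$, so that $t'\le s\le2t'$. Gaussian convolution gives
$$e^{-U_{t'}(\phi')}=\text{const}\cdot\int e^{-U_t(\phi)-\frac s2|\phi-\phi'|^2}\,d\phi .$$
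Let $\nu$ be the probability measure proportional to the integrand. Differentiation gives
$$Q_{t'}(\phi')=s-s^2\operatorname{Cov}_\nu(\phi),\qquad (Q_{t'}\mathbf 1)_x=s\operatorname{Cov}_\nu(\phi_x,\partial_{\mathbf 1}U_t).\tag{4}$$
The second identity comes from $\nabla U_{t'}=\mathbb E_\nu\nabla U_t$.

Write $\Gamma_s(M)=s-s^2(M+s)^{-1}$, and note that $\Gamma_s\circ\Gamma_t=\Gamma_{t'}$. Our locality condition is
$$J_{xy}\le\exp(-t^{0.51}|x-y|)\quad\text{for all }\phi\text{ and all }x\neq y.\tag{Loc$_t$}$$

**Lemma 4.** Let $t$ be small. Assume (Loc$_t$), and assume $Q_t\ge-t^2$ everywhere. Then:

(a) $Q_{t'}(\phi')\le\mathbb E_\nu Q_t$.

(b) If $-s/2\le M_-\le Q_t\le M_+$ everywhere, for constant matrices $M_\pm$, then $\Gamma_s(M_-)\le Q_{t'}\le\Gamma_s(M_+)$.

(c) (Loc$_{t'}$) holds. Moreover, with $\alpha=t'^{\,0.51}$,
$$|\operatorname{Cov}_\nu(\phi_x,F)|\le\frac2s\Big(\mathbb E_\nu\sum_ze^{-2\alpha|z-x|}|\partial_zF|^2\Big)^{1/2}.\tag{5}$$

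*Proof.* The measure $\nu$ is uniformly log-concave. The Brascamp–Lieb and Cramér–Rao inequalities give
$$(\mathbb E_\nu Q_t+s)^{-1}\le\operatorname{Cov}_\nu(\phi)\le\mathbb E_\nu(Q_t+s)^{-1}.$$
Together with (4) and $\Gamma_s(M)\le M$, this proves (a) and (b).

For (c), the Helffer–Sjöstrand formula [HS] states that $\operatorname{Cov}_\nu(\phi_x,F)=\mathbb E_\nu(u,\nabla F)$, where
$$(\mathcal L+Q_t+s)u=\delta_x .$$
Here $\mathcal L=\nabla^*\nabla\ge0$ acts on each component of $u$ in $L^2(\nu)$.

We use a Combes–Thomas weight $w_z=e^{\alpha|z-x|}$. The symmetric part of $wQ_tw^{-1}-Q_t$ has zero diagonal, and its other entries are bounded in modulus by $J_{yz}(\cosh(\alpha|y-z|)-1)$. Since $\|Q_t\|\le t$, we have $\|J\|\le2t$.

Let $\ell=t^{-0.51}\log^2(1/t)$. The entries with $|y-z|\le\ell$ contribute at most $2t\alpha^2\ell^2=2t^{1.51}\log^4(1/t)$ to the operator norm. The other entries contribute negligibly. The total is at most $s/4$.

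Testing the equation against $w^2u$ now gives $\frac s2\|wu\|^2\le\mathbb E_\nu u_x\le\|wu\|$. Hence $\|wu\|\le2/s$, which proves (5). Taking $F=\phi_y$ and using (4) gives (Loc$_{t'}$). ∎

## 3. Convexity at all scales

**Theorem 5.** There are absolute constants $K,t_0,\beta_0\in(0,1)$ with the following property. Take a free model with $\beta\le\beta_0$, and take $0<t\le t_0$, with $t\ge1/L$ in the case of the torus. Then (Loc$_t$) holds, and for all $\phi$,
$$|r_x|\le t^p\quad\text{for all }x,\tag{Row$_t$}$$
$$\sum_xw_x\sigma_x\le(K-t^{0.04})\sum_xw_x\quad\text{whenever $\log w$ is $t^{0.6}$-Lipschitz}.\tag{Stiff$_t$}$$
In particular $Q_t\ge-t^p$, by (3).

*Proof.* The constant $K$ is fixed in Step 3. We then take $t_0$ small, and finally $\beta_0$ small. It suffices to prove the three statements for $t\in[t_0^{3/2},t_0]$, and to show that they pass from $t$ to $t'=t^{3/2}$.

**Step 1: the initial scales.** Let $t\in[t_0^{3/2},t_0]$ and let $\beta\to0$. Lemma 3(c) gives (Loc$_t$) and (Stiff$_t$), and shows that $\sum_yJ_{xy}\to0$ uniformly.

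For the diagonal of $Q_t$, write $\operatorname{Var}h_x=\mathbb E\operatorname{Var}_xh_x+\operatorname{Cov}(g_x,h_x)$. The last term is at most $C\theta/t$, by the FKG argument in Lemma 3(c). The conditional law of $h_x$ has weight $e^{-v(n)}$, where $v$ has second differences in $[t,t+8\beta]$. Translate its mode to $0$. By dominated convergence, its variance becomes uniformly close to that of a weight $e^{-t(n-a)^2/2}$. By (P1), the latter variance is $1/t$ up to a negligible error. Thus (Row$_t$) holds for small $\beta$.

From now on assume the three statements at $t$. Lemma 4 gives (Loc$_{t'}$).

**Step 2: a local decomposition of the row sums.** Since the model is free, $U_t(\phi+\mathbf 1)=U_t(\phi)$. Define
$$D_y(\phi)=\partial_yU_t(\phi)-\int_0^1\partial_yU_t(\phi+a\mathbf 1)\,da .$$
On each line in the direction $\mathbf 1$, the function $D_y$ is 1-periodic with mean zero. Also
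$$\sum_yD_y=\partial_{\mathbf 1}U_t,\qquad|D_y|\le t^p,\qquad|\partial_zD_y|\le2e^{-t^{0.51}|z-y|}.\tag{6}$$
By (4),
$$(Q_{t'}\mathbf 1)_x=s\sum_y\operatorname{Cov}_\nu(\phi_x,D_y).$$
By (5) and (6), the terms with $|x-y|>1/t$ have negligible sum. In Step 3 we prove
$$|\operatorname{Cov}_\nu(\phi_x,D_y)|\le t^{2p-4}.\tag{7}$$
It follows that $|(Q_{t'}\mathbf 1)_x|\le t^{2p-5}\le t'^{\,p}$, which is (Row$_{t'}$).

**Step 3: proof of (7).** Let $n=\lfloor0.1\log_4(1/t)\rfloor$. For $1\le j\le n$ put
$$R_j=4^jt^{-0.6}\le t^{-0.7},\qquad\psi_j(z)=\min\{1,(2-|z-y|/R_j)_+\}.$$
Apply (Stiff$_t$) with $w_z=e^{-|z-y|/R_j}$. By (3),
$$Q_t(\psi_j)\le2R_j^{-2}\sum_{|z-y|\le2R_j}\sigma_z+t^p|\psi_j|^2\le C_0K,\tag{8}$$
where $C_0$ is absolute and does not depend on $K$. This is where two dimensions is essential. Fix $K$ by
$$(C_0+1)K=e^{-40p}.$$

For $i<j$, the supports of $\psi_i$ and $\mathbf 1-\psi_j$ are at distance at least $t^{-0.6}$. So (Loc$_t$) and (Row$_t$) give
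$$|(\psi_i,Q_t\psi_j)|\le|(\psi_i,r)|+\text{negligible}\le t^{p-2}.\tag{9}$$

Since $\sum_j|\psi_j|^2\le Ct^{-1.4}\le K/s$, a Gaussian vector with mean $\phi'$ and covariance $s^{-1}I$ can be written as
$$\phi=\phi'+\zeta+\sum_ja_j\psi_j .$$
Here the $a_j$ are independent $N(0,1/K)$ variables, and $\zeta$ is an independent Gaussian vector. Weighting this joint law by $e^{-U_t(\phi)}$ gives $\phi$ the law $\nu$.

Condition on $\zeta$. Then $a$ has law $\pi\propto e^{-W}$, where $W$ is uniformly convex. By (8) and (9),
$$K/2\le\partial_j^2W\le e^{-40p},\qquad|\partial_i\partial_jW|\le t^{p-2}\quad(i\ne j).$$
Use coordinates $u=a-a^*$ centred at the minimiser $a^*$, and normalise the minimum of $W$ to be zero. Let $\phi^*$ be the field at $u=0$.

Put $W_0(u)=\sum_jW(u_je_j)$ and $\pi_0\propto e^{-W_0}$. Then $|W-W_0|\le nt^{p-2}|u|^2$. Under $\pi_0$ the $u_j$ are independent, with uniform Gaussian tails. Therefore
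$$\|d\pi/d\pi_0-1\|_{L^2(\pi_0)}\le Cn^2t^{p-2}\le t^{p-3}.\tag{10}$$

Every $\psi_j$ equals $1$ within distance $t^{-0.6}$ of $y$. So by (6),
$$D_y(\phi)=g(u_1+\dots+u_n)+O(t^{3p}|u|),\qquad g(v):=D_y(\phi^*+v\mathbf 1).\tag{11}$$

We now average over the $u_j$ one at a time. Let $f$ be continuous and 1-periodic with mean zero. It has a primitive $G$ with $\|G\|_\infty\le\|f\|_\infty$. If $u_j$ has density $e^{-\omega}$, integration by parts gives
$$|\mathbb Ef(v+u_j)|=|\mathbb E\,G(v+u_j)\omega'(u_j)|\le\|f\|_\infty(\mathbb E\omega'')^{1/2}\le e^{-20p}\|f\|_\infty .$$
The function $v\mapsto\mathbb Ef(v+u_j)$ is again periodic with mean zero, so this bound can be iterated. Since $n-1\ge\frac1{20}\log(1/t)$, we obtain for every $i$
$$\big|\mathbb E_{\pi_0}[g(u_1+\dots+u_n)\mid u_i]\big|\le e^{-20p(n-1)}t^p\le t^{2p}.\tag{12}$$

Write $X=\phi_x-\mathbb E_\nu\phi_x=X^*+\sum_iu_i\psi_i(x)$, where $X^*$ depends only on $\zeta$. By (10), (11), (12) and $|D_y|\le t^p$,
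$$|\mathbb E_\pi XD_y|\le Ct^{2p-3}(|X^*|+n)\le Ct^{2p-3}(\mathbb E_\pi|X|+n).$$
Average over $\zeta$ and use $\operatorname{Var}_\nu\phi_x\le2/s$. This proves (7).

**Step 4: the stiffness.** Let $\log w$ be $t'^{\,0.6}$-Lipschitz. Choose $\lambda\in[t'^{\,0.56},2t'^{\,0.56}]$. On the torus, take $\lambda\in2\pi\mathbb Z/L$, which is possible because $1/L\le t'$. Put $f_j(x)=\sqrt{w_x}\,e^{i\lambda x_j}$ for $j=1,2$.

For $z=|x-y|\le t'^{\,-0.52}$, Taylor expansion gives
$$\sum_j|f_j(x)-f_j(y)|^2=w_x\lambda^2z^2\big(1+O(t'^{\,1.2}\lambda^{-2}+t'^{\,0.6}z+\lambda^2z^2)\big).$$
The relative error is $O(t'^{\,0.08})$. More distant pairs contribute negligibly at both scales $t$ and $t'$.

Using (3) and the row-sum bounds, we get for $\tau\in\{t,t'\}$
$$\lambda^{-2}\sum_jQ_\tau(f_j)=\big(1+O(t'^{\,0.08})\big)\sum_xw_x\sigma_x^{(\tau)}+O(t')\sum_xw_x .$$
Lemma 4(a) and (Stiff$_t$) now give
$$\sum_xw_x\sigma^{(t')}_x\le\big(K-t^{0.04}+Ct'^{\,0.08}\big)\sum_xw_x\le(K-t'^{\,0.04})\sum_xw_x .$$
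This is (Stiff$_{t'}$). ∎

## 4. Boundary conditions for the Discrete Gaussian model

Fix a finite $\Lambda\subset\mathbb Z^2$. For a rectangle $B$, let $A_B(f)$ be the sum of $(f_x-f_y)^2$ over the edges of $B$, with $f=0$ on the *pinned* sites $B\setminus\Lambda$. Let $Q_t^B$ be the Hessian (2) for the model $H=\frac\beta2A_B$ on $B\cap\Lambda$. This model is free if $B\subset\Lambda$. If $B$ contains $\Lambda$ and its neighbours, then $A_B=A$.

Throughout this section $\beta$ is small, and
$$t\le\beta^{1/2},\qquad\kappa\in[\beta/2,2\beta],\qquad\rho=t^{-2},\qquad R=\lceil t^{-19}\rceil .$$
A rectangle is *small* if both sides are at most $R$.

The entry $t(\kappa A_B+t)^{-1}_{xy}$ is the probability that a random walk from $x$ is at $y$ at an independent exponential time of rate $t$. The walk crosses each edge of $B$ at rate $\kappa$ and is absorbed at pinned sites. It makes $k$ or more jumps with probability at most $(1-t)^k$. So, up to negligible errors in $\ell^1$, row $x$ of $\Gamma_t(\kappa A_B)$ is supported within distance $\rho$ of $x$ and depends only on that neighbourhood. The next lemma gives a similar statement for $Q_t$.

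**Lemma 6.** Assume (Loc$_t$) for all rectangles. Let $B\subset X$ be rectangles, with $B$ small. For every $\phi$ there is a field $\phi^B$ with the following property. If $x\in B\cap\Lambda$ and $\operatorname{dist}(x,X\setminus B)\ge3\rho$, then the $x$-rows of $Q_t^X(\phi)$ and $Q_t^B(\phi^B)$ differ negligibly in $\ell^1$.

*Proof.* Let $a=(\beta A_X+t)^{-1}t\phi$ be the centre of the Gaussian weight. The mean of a one-dimensional discrete Gaussian lies within $1$ of its centre, by monotonicity and by symmetry at integer centres. Conditioning on all sites but one gives $\|(\beta A_X+t)(\mathbb Eh-a)\|_\infty\le1$. The maximum principle then gives
$$\|\mathbb Eh-a\|_\infty\le1/t.\tag{13}$$
The same bound holds on $B$.

Let $S$ be the set of sites of $B\cap\Lambda$ adjacent to $X\setminus B$. Choose $\phi^B$ so that the model on $B$ has centre $a|_B$. Then $\phi^B=\phi$ off $S$. Put $\phi^\pm=\phi^B\pm t^{-3}1_S$. These changes move the centre on $S$ by at least $t^{-2}$.

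Let $h$ be the field on $X$, and let $h^B,h^\pm$ be the fields on $B$ corresponding to $\phi^B,\phi^\pm$. By (13) and Lemma 3(a), both $h$ and $h^B$ lie between $h^-$ and $h^+$ on $S$, outside an event of negligible probability. All four fields have the same monotone conditional law on $B\setminus S$ given the heights on $S$. We can therefore couple them so that, outside that event, the ordering holds on all of $B$.

Suppose $\operatorname{dist}(y,S)\ge\rho$. Since $\partial_{\phi_z}\mathbb Eh_y=J_{yz}/t$, the difference $\mathbb E(h_y^+-h_y^-)$ is negligible. The heights are integers, and all four fields minus $a$ have moments polynomially bounded in $1/t$. Hence $h_y=h^B_y$ outside an event of negligible probability.

It follows that the two covariances of $(h_x,h_y)$ agree up to a negligible error whenever $|x-y|\le\rho$. The remaining entries have negligible sum by (Loc$_t$). ∎

**Lemma 7.** Assume (Loc$_t$) for all rectangles. Fix a sign, and put $N^B=\pm(Q_t^B-\Gamma_t(\kappa A_B))$. Suppose that $N^B\ge-t^{p/2}$ for all small $B$ and all fields. Then, for all rectangles $X$ and all fields,
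$$N^X\ge-t^6A_X-Ct^p .$$

*Proof.* **Row sums.** Suppose $X$ has no pinned site within $\ell^\infty$-distance $3\rho$ of $x$. The intersection of $X$ with that square carries a free model. Lemma 6 and Theorem 5 give
$$|(N^X\mathbf 1)_x|\le2t^p.\tag{14}$$

**Small rectangles.** If a small $B$ has a pinned site, then $|f|^2\le CR^3A_B(f)$. Otherwise the same bound holds for $f-\bar f$, where $\bar f$ is the average of $f$. In that case (3) and (14) give $|N^B(f)-N^B(f-\bar f)|\le Ct^p|f|^2$. Since $CR^3t^{p/2}\le t^7$, in both cases
$$N^B\ge-t^7A_B-Ct^p.\tag{15}$$

**Gluing.** Cut $X$ into small rectangles $B$ along a grid of mesh $R$. Put
$$Y=N^X(\phi)-\bigoplus_BN^B(\phi^B).$$
The entries of $Y$ are bounded. In each row, those with $|x-y|>\rho$ have negligible sum. By Lemma 6, the rows of sites farther than $3\rho$ from the grid are negligible.

Apply (3) to $Y$, and use (14). Up to an error $Ct^p|f|^2$, only two kinds of terms remain, both with $x$ within $3\rho$ of the grid:

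- terms of size at most $C(f_x-f_y)^2$, with $|x-y|\le\rho$;
- terms of size at most $C\rho^2f_x^2$, with $x$ within $C\rho$ of a pinned site of $X$.

Bound each term by Cauchy–Schwarz along a path in $X$ of length at most $C\rho$. Each edge is used at most $C\rho^4$ times by the first kind and at most $C\rho^2$ times by the second. Hence
$$|Y(f)|\le C\rho^5\sum_{e\text{ within }C\rho\text{ of the grid}}(\nabla_ef)^2+Ct^p|f|^2 .$$
Combine this with (15) and $\sum_BA_B\le A_X$, and average over the $R^2$ translates of the grid. Each edge appears in the last sum for a fraction at most $C\rho/R$ of the translates. Since $\rho^6/R\le t^7$, the lemma follows. ∎

**Proposition 8.** For $H=\frac\beta2A$, all $0<t\le\beta^{1/2}$ and all $\phi$,
$$(2\beta A+t)^{-1}-Ct^{p-2}\le\operatorname{Cov}_{t,\phi}(h)\le(\tfrac\beta2A+t)^{-1}+Ct^{p-2}.$$

*Proof.* We show by induction that all rectangles $X$ satisfy (Loc$_t$) and
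$$\Gamma_t(\kappa_-A_X)-Ct^p\le Q^X_t\le\Gamma_t(\kappa_+A_X)+Ct^p,\tag{16}$$
for some $\kappa_\pm=\kappa_\pm(t)\in[\beta/2,2\beta]$. Here $C$ is the constant of Lemma 7.

For $a\in[0,8]$ we have $\partial_\kappa\Gamma_t(\kappa a)=a(1+\kappa a/t)^{-2}\ge t^3a$. So the term $t^6A_X$ in Lemma 7 can be absorbed by changing $\kappa$ by $t^3$.

First let $t\in[\beta^{3/4},\beta^{1/2}]$. Lemma 3(c) gives (Loc$_t$). By (P1), $Q_t^B-\Gamma_t(\beta A_B)$ is negligible for small $B$. Lemma 7 then gives (16) with $\kappa_\pm=\beta\pm t^3$.

Now assume the claim at $t$. Lemma 4(c) gives (Loc$_{t'}$). Since $0\le\Gamma_s'\le4$ on $[-s/2,\infty)$, Lemma 4(b) gives
$$\Gamma_{t'}(\kappa_-A_X)-4Ct^p\le Q_{t'}^X\le\Gamma_{t'}(\kappa_+A_X)+4Ct^p .$$
As $4Ct^p\le t'^{\,p/2}$, Lemma 7 applies at scale $t'$. It gives (16) at $t'$, with each of $\kappa_\pm$ changed by $t'^{\,3}$.

The total change in $\kappa_\pm$ along the iteration is at most $2\beta^{3/2}\le\beta/2$, and every $t\le\beta^{1/2}$ is reached. Finally, take $X$ large and use (2). ∎

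## 5. Proof of Theorem 1

For part (a), take $\phi=b/t$ in Proposition 8 and let $t\to0$.

For the dynamics we use the following standard lemma; see [CE] and [BB21]. We include its short proof.

**Lemma 9.** Let $\mu$ be a probability measure on $\mathbb Z^\Lambda$ with Gaussian tails, and let $M\ge0$. Let $\mu_u$ be the conditional law of $h\sim\mu$ given $(vM^{1/2}h+B_v)_{v\le u}$, where $B$ is an independent Brownian motion. Thus $\mu_u$ is a random linear tilt of $e^{-uM(h)/2}\mu$.

Suppose that every such tilt satisfies $\|M^{1/2}\operatorname{Cov}(h)M^{1/2}\|\le\chi(u)$. Then, for $\Phi=\operatorname{Var}$ or $\Phi=\operatorname{Ent}$ and bounded $F$,
$$\Phi^{\mu}(F)\le e^{\int_0^T\chi}\;\mathbb E\,\Phi^{\mu_T}(F),\qquad \mathbb E\sum_x\mathbb E_{\mu_T}\Phi^{\mu_T}_x(F)\le\sum_x\mathbb E_\mu\Phi^\mu_x(F).$$

*Proof.* The martingale $F_u=\mathbb E_{\mu_u}F$ has quadratic variation $|\xi_u|^2du$, where $\xi_u=M^{1/2}\operatorname{Cov}_{\mu_u}(h,F)$. By Itô's formula, the expected variance decreases at rate $\mathbb E|\xi_u|^2$, and the expected entropy decreases at rate $\mathbb E[|\xi_u|^2/2F_u]$.

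Cauchy–Schwarz gives $|\xi_u|^2\le\chi(u)\operatorname{Var}^{\mu_u}F$. The bound on all tilts makes $M^{1/2}h$ sub-Gaussian with variance parameter $\chi(u)$. The entropy inequality therefore gives $|\xi_u|^2\le2\chi(u)F_u\operatorname{Ent}^{\mu_u}F$. Grönwall's lemma proves the first claim. The second is Jensen's inequality. ∎

**Upper bounds in (b).** Let $t_1=C_1\beta$, where $C_1$ is an absolute constant large enough that $4\theta\le1/2$ at $t_1$. For small $\beta$ we have $t_1\le\beta^{1/2}$.

Apply Lemma 9 to $\mu^b$ with $M=I$ and $T=t_1$. By Proposition 8, the resulting factor is at most
$$\exp\int_0^{t_1}\Big(\frac1{\beta\lambda_1/2+u}+Cu^{p-2}\Big)du\le2\Big(1+\frac{2C_1}{\lambda_1}\Big)\le\frac C{\lambda_1}.$$

Apply Lemma 9 again, to each resulting measure $\mu_{t_1,\phi}$, now with $M=\beta(8-A)\ge0$ and $T=1$. At time $u$ the quadratic part of the Hamiltonian is $(1-u)\beta A+t_1+8\beta u$. By Lemma 3(c) the covariance has norm at most $C/t_1$, so $\chi(u)\le C$.

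At $u=1$ the measure is a product measure, for which $\Phi\le\sum_x\mathbb E\Phi_x$. The second claim of Lemma 9 now gives
$$\Phi(F)\le C\lambda_1^{-1}\sum_x\mathbb E\,\Phi_x(F)$$
under $\mu^b$, for both variance and entropy.

**Lower bound in (b).** Let $F=(f,h)$, where $f$ is a unit eigenvector for $\lambda_1$. By (a), $\operatorname{Var}F\ge1/(2\beta\lambda_1)$. Each one-site conditional law has weight $e^{-2\beta(n-a)^2}$, so its variance is at most $C/\beta$ by Lemma 3(a). Hence $\mathcal E(F)\le C/\beta$, and $T_{\rm rel}\ge c/\lambda_1$.

**Part (c).** Jensen's inequality gives $\operatorname{Ent}_xF\le\operatorname{Cov}_x(F,\log F)$. So by (b), relative entropy decays along the dynamics at rate at least $c\lambda_1$. Its initial value is
$$\log\frac1{\mu^b(h)}=\frac\beta2A(h-m)+\log\sum_{h'}e^{-\beta A(h'-m)/2}.$$
The first term is at most $4\beta|h-m|^2$. In the second, keep only the edge to the left of each site and sum from right to left. This gives the bound $|\Lambda|\log(C/\beta)$. Pinsker's inequality completes the proof. ∎

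## 6. Proof of Theorem 2

We use two published results.

- **Lee–Vempala [LV].** A log-concave probability measure on $\mathbb R^n$ with covariance matrix $S$ has Poincaré constant at most $C\|S\|_{\rm HS}$.
- **Wu [W].** Suppose a spin system has finite second moments, and its Dobrushin matrix for the Wasserstein distance $W_1$ has spectral radius $\gamma<1$. Then $(1-\gamma)\operatorname{Var}F\le\mathcal E(F)$.

Throughout this section, $t=1/L\le t_0$.

**The general upper bound.** Let $\phi$ be $h$ plus white noise of variance $1/t$. Its law $\nu_t\propto e^{-U_t}$ lives on $\mathbb R^\Lambda/\mathbb Z\mathbf 1$, which is the product of $\mathbf 1^\perp$ and a circle of length $L$. Put
$$\bar U=\int_0^1U_t(\cdot+a\mathbf 1)\,da .$$
The Hessian of $\bar U$ has zero row sums and nonpositive off-diagonal entries, so $\bar U$ is convex by (3). By periodicity and (Row$_t$), $|U_t-\bar U|\le L^2t^p$.

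Thus $\nu_t$ has density between $1/2$ and $2$ with respect to the product of a log-concave measure and the uniform measure on the circle. The covariance of $\nu_t$ on $\mathbf 1^\perp$ is $\Sigma+t^{-1}I$. By [LV] and bounded perturbation, the Poincaré constant of $\nu_t$ satisfies
$$C_P\le C(L^2+\|\Sigma\|_{\rm HS}).$$

By FKG, (2) and Theorem 5, the matrix $\operatorname{Cov}_{u,\phi}(h)$ has nonnegative entries and row sums at most $1/u+u^{p-2}$, for $u\in[t,t_0]$. Hence
$$\|\operatorname{Cov}_{u,\phi}(h)\|\le1/u+u^{p-2}.\tag{17}$$

Let $F$ be a bounded function of the gradients of $h$, and put $G(\phi)=\mathbb E_{t,\phi}F$. By (17),
$$|\nabla G|^2=t^2|\operatorname{Cov}_{t,\phi}(h,F)|^2\le2t\operatorname{Var}_{t,\phi}F .$$
Therefore
$$\operatorname{Var}F=\mathbb E\operatorname{Var}_{t,\phi}F+\operatorname{Var}_{\nu_t}G\le(1+2tC_P)\,\mathbb E\operatorname{Var}_{t,\phi}F .$$

Apply Lemma 9 to $\mu_{t,\phi}$, with $M=I$ and $T=t_0-t$. By (17), this costs a factor at most $C/t$. At scale $t_0$, Lemma 3(b) and monotonicity bound the row sums of the Dobrushin matrix by $4\theta\le1/2$, so [W] applies. We get $\mathbb E\operatorname{Var}_{t,\phi}F\le(C/t)\,\mathcal E(F)$. Hence
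$$T_{\rm rel}\le C(1/t+C_P)\le C(L^2+\|\Sigma\|_{\rm HS}).$$

**The SOS covariance.** We use the classical Gaussian mixture
$$e^{-\beta|n|}=\text{const}\cdot\int_0^\infty e^{-n^2/2v}\,v^{-1/2}e^{-\beta^2v/2}\,dv .$$
It introduces edge variables $v_e$ with $\mathbb E[v_e\mid h]=|\nabla_eh|/\beta+1/\beta^2$.

Let $Z_\beta$ be the partition function. We have $Z_\beta\ge1$, and summing along a spanning tree gives $Z_{\beta/2}\le C_\beta^{L^2}$. By Jensen's inequality,
$$\frac\beta2\,\mathbb E\sum_e|\nabla_eh|\le\log(Z_{\beta/2}/Z_\beta)\le C_\beta L^2 .$$
All edges are equivalent, so $\mathbb Ev_e\le C_\beta$.

Let $A$ now denote the Laplacian of the torus, and take $f\perp\mathbf 1$. Given $v$, and with one height fixed at zero, $h$ is a centred lattice Gaussian. By (P2) and the identity $(f,g)=(\nabla A^{-1}f,\nabla g)$,
$$\mathbb E[(f,h)^2\mid v]\le\sup_g\Big(2(f,g)-\sum_e\frac{(\nabla_eg)^2}{v_e}\Big)\le\sum_ev_e(\nabla_eA^{-1}f)^2 .$$
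Thus $\Sigma\le C_\beta A^{-1}$ on $\mathbf 1^\perp$. It follows that
$$\|\Sigma\|_{\rm HS}^2\le C_\beta L^4\sum_{k\in\mathbb Z^2\setminus\{0\}}|k|^{-4}\le C_\beta L^4,$$
so $T_{\rm rel}\le C_\beta L^2$.

**The lower bound.** Take $f_x=\cos(2\pi x_1/L)$. By (3), (Row$_t$) and (Stiff$_t$) with $w\equiv1$, we have $Q_t(f)\le C$. The Cramér–Rao inequality gives
$$\operatorname{Var}_{\nu_t}(f,\phi)\ge|f|^4/\mathbb E\,Q_t(f)\ge cL^4 .$$
The noise contributes only $|f|^2/t\le L^3$ to this variance. Hence $\operatorname{Var}(f,h)\ge cL^4$ for large $L$.

On the other hand, the bound $\Sigma\le C_\beta A^{-1}$ gives $\mathbb E\operatorname{Var}_xh_x\le\mathbb E(\nabla_eh)^2\le C_\beta$ for any edge $e$ at $x$. So $\mathcal E((f,h))\le C_\beta L^2$, and $T_{\rm rel}\ge c_\beta L^2$. ∎
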